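\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\US}{\mathbb S^2}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\D}{\mathcal D}
\newcommand{\Lie}{\mathcal L}
\newcommand{\id}{\mathrm{id}}
\newcommand{\nrm}[1]{\|#1\|}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Rot}{Rot}
\DeclareMathOperator{\Mob}{M\ddot{o}b}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Ant}{Ant}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}[defi]{Claim}
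\numberwithin{equation}{section}

\title{On the existence of flows in closed transitive groups of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed group of smooth diffeomorphisms of a closed manifold, acting transitively and preserving no proper distribution, contains enough flows to span every tangent space. The group is not assumed to be locally compact, to be connected, or to contain a single isotopy. As a consequence, we classify all closed transitive groups of orientation preserving smooth diffeomorphisms of the 2-sphere: up to smooth conjugacy, there are exactly seven.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected smooth manifold of dimension $n\ge2$, and let $\Diff(M)$ be the group of its $C^\infty$ diffeomorphisms. The words \emph{closed} and \emph{dense} will refer to the $C^\infty$ topology. The closed subgroups acting transitively can be thought of as the homogeneous geometries on $M$, and it is natural to ask for a list of them.

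For homeomorphisms of the circle, such a list was conjectured by Ghys \cite{Gh01}. Giblin and Markovic \cite{GM} established it for the groups that contain a nontrivial path. Le Roux \cite{LeR} raised the corresponding question on the sphere. Kwakkel and Tal \cite{KT} drew up a diagram of seven groups containing the rotations and asked whether it is complete. They also asked whether a closed transitive group can fail to contain a compact transitive one. Lakatos and Tal \cite{LT} then proved that a group of $C^1$ diffeomorphisms properly containing the M\"obius group is arc $4$-transitive.

Each of these theorems starts from a group in which some continuous motion is already present. So does the local classification of Lie and Cartan, which starts from vector fields. Inside a Lie group, the closed subgroup theorem would supply these vector fields, but it fails in $\Diff(M)$. Consider the maps
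\[
(x,y)\mapsto\Big(x,\;y+\sum_{k\ge1}a_k\cos 2\pi kx\Big),\qquad a_k\in2^{-k}\mathbb Z,\quad (a_k)\text{ rapidly decreasing},
\]
of the torus. They form a closed, totally disconnected group, and yet the orbit of the origin is a whole circle. Our main result shows that transitivity on all of $M$ rules out this behaviour, provided that the isotropy is irreducible.

\begin{thma}
Let $G\subset\Diff(M)$ be a closed and transitive subgroup which preserves no distribution other than $0$ and $TM$. Then every tangent vector of $M$ is the velocity of a smooth flow contained in $G$.
\end{thma}

The hypothesis on distributions is automatic on surfaces of nonzero Euler characteristic and on spheres of even dimension, whose tangent bundles have no proper subbundles. On these manifolds, the theorem applies to every closed transitive group.

On the 2-sphere this leads to a complete list. Let $\Diff_+(\US)$ be the orientation preserving group. Inside it, let $\Rot$, $\Mob$ and $\Lin$ denote the rotations, the M\"obius transformations and $\mathrm{SL}_3(\RR)$ acting on rays. Let $\Ant$ be the centralizer of the antipodal map, let $\Diff_\lambda$ be the area preserving subgroup, and let $\Ant_\lambda=\Ant\cap\Diff_\lambda$.

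\begin{thmb}
Every closed and transitive subgroup of $\Diff_+(\US)$ is smoothly conjugate to exactly one of
\[
\Rot,\quad\Mob,\quad\Lin,\quad\Ant_\lambda,\quad\Ant,\quad\Diff_\lambda,\quad\Diff_+(\US).
\]
\end{thmb}

In particular, every such group is connected and contains a conjugate of the rotations. This settles the $C^\infty$ versions of the questions of Le Roux and of Kwakkel and Tal. It also determines what the higher orders of transitivity mean. Following \cite{LT}, a group is \emph{arc $k$-transitive} if any $k$ distinct points can be taken to any other $k$ distinct points by an isotopy in the group starting at the identity.

\begin{thmc}
Let $\Gamma$ be any subgroup of $\Diff_+(\US)$.
\begin{enumerate}[\bfseries(1)]
\item If $\Gamma$ is $2$-transitive, its closure is conjugate to $\Mob$, $\Diff_\lambda$ or $\Diff_+(\US)$.
\item If $\Gamma$ is $4$-transitive, its closure is arc $k$-transitive for every $k$.
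\item If $\Gamma$ properly contains $\Mob$, it is dense in $\Diff_+(\US)$.
\end{enumerate}
\end{thmc}

Our proofs use $C^\infty$ regularity in an essential way. We make no claim about groups of homeomorphisms, or about the $C^1$ setting of \cite{LT}. We also leave open whether Theorem A holds in the presence of an invariant distribution.

The closest precedents for Theorem A are the vector fields found by Nakai \cite{Nak}, Rebelo \cite{Reb}, Belliart \cite{Bel} and Loray and Rebelo \cite{LoR} in the closure of nondiscrete pseudogroups. They are obtained by rescaling near a contracting fixed point, and they are local: the approximating elements are not controlled outside of a chart. Here the flows must be global, and there may be no contracting fixed point at all. From that theory we borrow the iterated commutators of Ghys \cite{Gh93}; see also \cite{ER}. The symbol estimate of Section \ref{sec:concl} is related to the one used by DeWitt and Dolgopyat \cite{DD} for random diffeomorphisms. In Section \ref{sec:sphere} we use Razmyslov's idea \cite{Raz} of realizing multiplication operators by alternating Lie polynomials.

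\subsection{Preliminaries}

Fix an embedding $\iota$ of $M$ in a Euclidean space, and the induced metric. The $C^r$ norm of a vector field $Y$ is denoted by $|Y|_r$. A diffeomorphism $g$ which is $C^1$-close to the identity has the form $g(x)=\exp_x(\ell(g)(x))$ for a small vector field $\ell(g)$, and we write $|g|_r=|\ell(g)|_r$.

For an arbitrary diffeomorphism $h$, let $N_r(h)$ be the larger of the norms of the operators $u\mapsto u\circ h^{\pm1}$ on $C^r(M)$, normed by $\sum_{i\le r}\sup|\nabla^iu|$. The function $N_r$ is submultiplicative and bounded on compact sets, and $|h_*Y|_r\le CN_{r+1}(h)^2|Y|_r$.

The letters $c$ and $C$ stand for small and large positive constants. They may depend on $M$, on the group and on the indices of the norms, but never on the number of factors in a product. We shall use the following standard estimates, for $r\ge1$.
\begin{enumerate}[(E1)]
\item $|Y|_r\le C|Y|_0^{1-r/k}|Y|_k^{r/k}$ for $k\ge r$.
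\item If $|g|_1\le c$, then $N_r(g)\le1+C|g|_r$, and $|hgh^{-1}|_r\le C|g|_r$ for $h$ in a fixed compact set. If $\sum|g_i|_1\le c$, then $|g_1^{\pm1}\cdots g_m^{\pm1}|_r\le C\sum|g_i|_r$. Here $c$ does not depend on $r$.
\item If $\sum|g_i|_{r+1}\le c$, then $|\ell(g_1\cdots g_m)-\sum\ell(g_i)|_r\le C(\sum|g_i|_{r+1})^2$.
\item If $N_{r+2}(h)^2|g|_r\le c$, then $|\ell(hgh^{-1})-h_*\ell(g)|_r\le CN_{r+2}(h)^4|g|_r^2$.
\item If $|g|_3,|g'|_3\le t\le c$, then $|\ell(gg'g^{-1}g'^{-1})+[\ell(g),\ell(g')]|_0\le Ct^3$.
\end{enumerate}
The first two are the interpolation and tame composition inequalities \cite[II.2]{Ham}. For a long product, one adds a factor $g_i$ at a time: the $C^r$ norm of the displacement is multiplied by at most $1+C|g_i|_1$ and increased by at most $C|g_i|_r$. The other three come from Taylor's formula. For instance, in $C^r$ we have
\[
u\circ g=u+\ell(g)u+O(|g|_r^2\nrm{u}_{C^{r+2}}),
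\]
and (E4) follows by taking $u=\iota\circ h$ and composing with $h^{-1}$.

\begin{defi}
The \emph{Lie algebra} $\g$ of a closed subgroup $G\subset\Diff(M)$ is the set of smooth vector fields whose flow is contained in $G$.
\end{defi}

\begin{lemma}\label{lem:euler}
Let $X$ be a smooth vector field. Suppose that for every $r$ there are $\gamma_j\in G$ and $t_j\searrow0$ such that $\ell(\gamma_j)/t_j\to X$ in $C^r$. Then $X\in\g$.
\end{lemma}
\begin{proof}
Fix $t>0$. By the convergence of Euler's method, $\gamma_j^{\lfloor t/t_j\rfloor}$ converges uniformly to the time $t$ map of $X$. Since $N_r(\gamma_j)\le1+Ct_j$, these powers are bounded in $C^r$, so they converge in $C^{r-1}$. As $r$ is arbitrary and $G$ is closed, the limit lies in $G$.
\end{proof}

Together with (E3), this shows that $\g$ is a vector space. It is closed and $G$-invariant, and hence a Lie algebra; compare \cite[Appendix B]{BGH}.

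\subsection{Paper outline}

A transitive group contains elements $g\ne\id$ arbitrarily close to the identity. The difficulty is that the fields $\ell(g)/|g|_0$ may oscillate faster and faster, and so have no nonzero limit. We remove these oscillations inside the group.

In Section \ref{sec:trans} we show that they can only occur along covectors which $G$ is able to contract. In Section \ref{sec:ladder} we construct elements at every small scale, pointing in all directions. In Section \ref{sec:smooth} these elements become the jumps of a random walk on $G$ whose averaging operator is smoothing. Theorem A is proved in Section \ref{sec:concl}: we conjugate a small element until its low frequencies are not negligible, and then multiply many random conjugates of the result, so that the high frequencies cancel. Theorems B and C are proved in Section \ref{sec:sphere}.

\section{Transitive groups}\label{sec:trans}

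Until the end of Section \ref{sec:concl}, $G$ is as in Theorem A. It is an uncountable Polish group, so it is not discrete. Fix $x_0\in M$ and let $V=T_{x_0}M$. By Effros' theorem \cite{Eff}, the map $g\mapsto g(x_0)$ from $G$ onto $M$ is open. An open continuous surjection from a complete metric space onto a compact one is already onto when restricted to some compact subset \cite[IX, \S2.10]{Bou}. Thus there is a compact set $K_0\subset G$ with $K_0x_0=M$.

Let $H_x\subset\mathrm{GL}(T_xM)$ be the closure of the group of derivatives at $x$ of the stabilizer $G_x$, and let $\h_x$ be its Lie algebra. Write $H=H_{x_0}$.

\begin{lemma}\label{lem:D}
The spaces $\h_x$ form a smooth subbundle $\h$ of $\End(TM)$, and $H$ acts irreducibly on $V$. There is a first order linear differential operator $\D$ from $TM$ to $\End(TM)/\h$, with symbol $v\mapsto v\otimes\xi\bmod\h$, such that
\begin{equation}\label{eq:D}
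|\D\ell(g)|_r\le C|g|_{r+1}^2\quad\text{whenever $g\in G$ and $|g|_{r+1}\le c$.}
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal B$ be the bundle of linear isomorphisms $V\to T_xM$. The formula $\psi(gx_0)=Dg(x_0)H$ defines a $G$-invariant section $\psi$ of $\mathcal B/H$. Its graph $K_0\psi(x_0)$ is compact, and $G$ acts transitively on it by diffeomorphisms of $\mathcal B/H$.

A locally compact subset of a manifold whose points can all be taken to one another by ambient $C^k$ diffeomorphisms preserving it is a $C^k$ submanifold. This is due to Repov\v{s}, Skopenkov and \v{S}\v{c}epin \cite{RSS} for $k=1$, and to Wilkinson \cite[Theorem B]{Wil} in general. So the graph is a smooth submanifold. Its projection to $M$ is a smooth bijection, of constant rank by equivariance, and hence a diffeomorphism. Thus $\psi$ is smooth, and so is $\h$. An $H$-invariant subspace of $V$ spreads to a smooth invariant distribution, so $H$ is irreducible.

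For $g$ near the identity, $g_*\psi=\psi$ is a smooth equation on the $1$-jet of $\ell(g)$, which is satisfied by $\ell(g)=0$. Let $\D$ be its linearization, that is, the Lie derivative of $\psi$. If $Y(x)=0$, then $\D Y(x)$ is, up to sign, the class of $DY(x)$ modulo $\h_x$. This gives the symbol, and Taylor's formula gives \eqref{eq:D}.
\end{proof}

\begin{lemma}\label{lem:K}
There are a compact set $K\subset G$ and $a>0$ with the following property. For every vector field $Y$ and every covector $\xi\in T^*M$, some $h\in K$ satisfies
\[
|\xi(h_*Y)|\ge a\,|\xi|\,|Y|_0 .
\]
\end{lemma}
\begin{proof}
Choose a finite set $F_0\subset G_{x_0}$ whose derivatives have the same linear span as $H$. By irreducibility, $\max_{f\in F_0}|\eta(Df\,v)|$ is positive for all unit $v\in V$ and $\eta\in V^*$, and therefore bounded below. Let $K=K_0F_0K_0^{-1}$, and move a point where $|Y|$ is maximal to the base point of $\xi$.
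\end{proof}

\begin{defi}
A nonzero covector $\xi\in T_x^*M$ is \emph{characteristic} if $v\otimes\xi\in\h_x$ for some $v\ne0$.
\end{defi}

\begin{lemma}\label{lem:elliptic}
If there is no characteristic covector, then $\g\ne0$.
\end{lemma}
\begin{proof}
Take $g_j\to\id$ in $G$ with $g_j\ne\id$, and let $Y_j=\ell(g_j)/|g_j|_0$. By (E1), $|g_j|_{r+1}\le C|g_j|_0^{2/3}$ for each $r$, so $\D Y_j\to0$ in $C^\infty$ by \eqref{eq:D}. The symbol of $\D$ is injective, so the elliptic estimates bound $Y_j$ in every $C^r$. A subsequence converges to a field of sup norm one, and Lemma \ref{lem:euler} applies.
\end{proof}

\begin{lemma}[The Contraction Lemma]\label{lem:contract}
If $\xi\in T^*_xM$ is characteristic, then its orbit under $G_x$ accumulates at $0$.
\end{lemma}
\begin{proof}
It suffices to find an element of $\h_x$ having $\xi$ as an eigencovector with a nonzero real eigenvalue. Let $e=v\otimes\xi\in\h_x$. If $\xi(v)\ne0$, then $e$ will do.

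Otherwise $e$ is nilpotent. The algebra $\h_x$ acts completely reducibly, because the sum of its minimal invariant subspaces is $H_x$-invariant. By the Jacobson--Morozov theorem \cite[III, Theorem 17]{Jac}, $e$ belongs to an $\mathfrak{sl}_2$-triple in $\h_x$. Since $e$ has rank one, $T_xM$ is the sum of the standard representation of this triple and a trivial one. The covector $\xi$ vanishes on $\ker e$, so it has weight $\pm1$ for the semisimple element of the triple.
\end{proof}

\section{A Ladder Lemma}\label{sec:ladder}

In this section and the next, we assume that a characteristic covector exists. Then the identity component of $H$ is not compact, since a rank one matrix generates an unbounded one-parameter group.

Our first aim is to show that the conjugates of a small element cannot almost commute.

\begin{lemma}\label{lem:f}
The kernel $G'$ of the action of $G$ on $H^1(M;\RR)$ contains elements $f$ with $\sup\nrm{Df}$ arbitrarily large.
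\end{lemma}
\begin{proof}
The subgroup $G'$ is open and normal. Its orbits are open, so it is transitive. Suppose that $\nrm{Dg}\le C_1$ for all $g\in G'$. For $h\in G_{x_0}$ and $g\in G'$, differentiating $hg=(hgh^{-1})h$ at $x_0$ gives $\nrm{Dh(gx_0)}\le C_1^2\nrm{Dh(x_0)}$.

Hence the elements $h\in G_{x_0}$ with $\nrm{Dh(x_0)}<2$ are uniformly Lipschitz. They act on $H^1(M;\RR)$ by bounded integer matrices, and so they lie in finitely many cosets of $G'_{x_0}$. The closure $H'$ of the group of derivatives of $G'_{x_0}$ is compact, and finitely many of its cosets cover a neighbourhood of the identity in $H$. So $H'$ is open in $H$, and the identity component of $H$ is compact. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:bracket}
There are a compact set $K'\subset G$ and $c>0$ such that, for every vector field $Y$ with $|Y|_0=1$, some $h,h'\in K'$ satisfy $|[h_*Y,h'_*Y]|_0\ge c$.
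\end{lemma}
\begin{proof}
Let $K$ and $a$ be as in Lemma \ref{lem:K}, and let $A$ bound $\nrm{Dh}$ for $h\in K$. Choose $f\in G'$ with $\sup\nrm{Df}>2nA/a+1$, and put $K'=K\cup fK$. Let $\beta$ be the supremum of the norms of the brackets in the statement. We derive a contradiction when $\beta$ is below a constant independent of $Y$.

In the compact family $\mathcal Y=\{h_*Y:h\in K\}$, choose $E_1,\dots,E_n$ spanning the largest possible volume at $x_0$. Wherever they form a frame, let $\theta^1,\dots,\theta^n$ be the dual coframe. By Cramer's rule, $|\theta^i(W)|\le1$ at $x_0$ for all $W\in\mathcal Y$.

At any point where $|\theta^i(W)|\le2$ for all $i$ and all $W\in\mathcal Y$, Lemma \ref{lem:K} gives $|\theta^i|\le2/a$. Moreover, for any field $W$,
\begin{equation}\label{eq:coef}
E_k\big(\theta^i(W)\big)=\theta^i\Big([E_k,W]-\sum_l\theta^l(W)[E_k,E_l]\Big).
\end{equation}
So at such a point the differentials of the functions $\theta^i(W)$, $W\in\mathcal Y$, are $O(\beta)$. For small $\beta$, a continuity argument along minimizing geodesics from $x_0$ shows that the $E_i$ form a frame on all of $M$, with $|\theta^i|\le2/a$.

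Since $d\theta^i(E_k,E_l)=-\theta^i([E_k,E_l])$, we have $d\theta^i=O(\beta)$. Let $\mathbf G$ be the Green operator of the Hodge Laplacian. The forms $\omega^i=\theta^i-d^*\mathbf G\,d\theta^i$ are closed. As $d^*\mathbf G$ is bounded on $C^0$, we have $\omega^i=\theta^i+O(\beta)$. In particular $|\int\omega^1\wedge\dots\wedge\omega^n|\ge c$, where $M$ is oriented by the frame.

By \eqref{eq:coef}, the functions $\theta^i(f_*E_k)$ are within $O(\beta)$ of constants $\rho_{ik}$. Thus
\[
f^*\omega^i=\sum_k\rho_{ik}\omega^k+O(\beta).
\]
But $f^*\omega^i-\omega^i$ is exact. Wedging with $n-1$ of the forms $\omega^l$ and integrating, we find that $\rho=I+O(\beta)$. Hence $f_*E_k=E_k+O(\beta)$, and $\nrm{Df}\le2nA/a+O(\beta)$. This contradicts the choice of $f$.
\end{proof}

From now on, $\delta_j=2^{-j}$. A bound $b_j\le\delta_j^{\,\theta-o(1)}$ means that, for every $\eta>0$, we have $b_j\le\delta_j^{\,\theta-\eta}$ for large $j$. Bounds of this type involving an index $r$ are claimed for each fixed $r$, with no uniformity in $r$.

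\begin{lemma}[The Ladder Lemma]\label{lem:ladder}
There are finite sets $\mathcal F_j\subset G$, for $j\ge j_0$, such that:
\begin{enumerate}[\bfseries(1)]
\item $\#\mathcal F_j\le\delta_j^{-o(1)}$, and $\max_{g\in\mathcal F_j}|g|_r\le\delta_j^{1-o(1)}$ for every $r$;
\item $\max_{g\in\mathcal F_j}|\xi(\ell(g))|\ge c\,\delta_j|\xi|$ for every covector $\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first construct a sequence $g_i\in G$ whose sizes $\epsilon_i=|g_i|_0>0$ satisfy
\begin{equation}\label{eq:seq}
\epsilon_i^3\le\epsilon_{i+1}\le\epsilon_i^{3/2},\qquad |g_{i+1}|_r\le C_r|g_i|_r\quad\text{for every }r\ge1.
\end{equation}
Start with $g_0\ne\id$ such that $|g_0|_{100}\le1$ and $\epsilon_0$ is very small. Suppose that $g_0,\dots,g_i$ have been constructed. Then $\epsilon_i\le\epsilon_0^{(3/2)^i}$ and $|g_i|_{100}\le C_{100}^i$. If $\epsilon_0$ is small enough, independently of $i$, (E1) gives $|g_i|_3\le\epsilon_i^{0.9}$.

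Apply Lemma \ref{lem:bracket} to $Y=\ell(g_i)/\epsilon_i$, and let $g_{i+1}$ be the commutator of $hg_ih^{-1}$ and $h'g_ih'^{-1}$. By (E4) and (E5),
\[
\ell(g_{i+1})=-\epsilon_i^2[h_*Y,h'_*Y]+O(\epsilon_i^{2.7})\quad\text{in }C^0.
\]
The norm of the bracket lies between $c$ and $C\epsilon_i^{-0.1}$. This gives the first part of \eqref{eq:seq}, and (E2) gives the second.

All norms of $g_i$ grow at most exponentially in $i$, while $\epsilon_i$ decreases doubly exponentially. By (E1), $|g_i|_r\le\epsilon_i^{1-o(1)}$ for every $r$.

Given a large $j$, choose $i$ with $\epsilon_i\le\delta_j<\epsilon_{i-1}$, and let $\gamma_j=g_i^{\lfloor\delta_j/\epsilon_i\rfloor}$. Since $\epsilon_i\ge\delta_j^3$, (E2) and (E3) give
\[
|\gamma_j|_r\le\delta_j^{1-o(1)},\qquad|\gamma_j|_0\ge\delta_j/4 .
\]
By Lemma \ref{lem:K} and (E4), for each unit covector $\xi$ there is $h\in K$ with $|\xi(\ell(h\gamma_jh^{-1}))|\ge a\delta_j/5$. These fields have $C^1$ norm at most $\delta_j^{1-o(1)}$. So the same $h$ works, with $a/10$ in place of $a/5$, on a ball of radius $\delta_j^{o(1)}$ around $\xi$ in the unit cotangent bundle. Cover this bundle by $\delta_j^{-o(1)}$ such balls, and let $\mathcal F_j$ consist of the corresponding conjugates.
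\end{proof}

\section{A Smoothing Lemma}\label{sec:smooth}

Let $\Lambda=(1+\nabla^*\nabla)^{1/2}$, acting on vector fields, and let $\nrm{Z}_s=\nrm{\Lambda^sZ}_{L^2}$ be the norm of the Sobolev space $H^s$. Write $\Lie_YZ=[Y,Z]$.

The operators $\Lambda^s$ and $\Lie_Y$ have scalar principal symbols, so $[\Lambda^s,\Lie_Y]$ has order $s$; see \cite{Tay}. Consequently, for each integer $s$ there is $r$ such that $\Lie_Y$ is skew-adjoint on $H^s$ up to an operator of norm $C|Y|_r$. Integrating along the isotopy $x\mapsto\exp_x(t\,\ell(g)(x))$, and enlarging $r$, we obtain for $|g|_r\le c$:
\begin{gather}
\big|\nrm{g_*Z}_s^2-\nrm{Z}_s^2\big|\le C|g|_r\nrm{Z}_s^2,\qquad\nrm{g_*Z-Z}_{s-1}\le C|g|_r\nrm{Z}_s,\label{eq:S1}\\
\nrm{g_*Z-Z+\Lie_{\ell(g)}Z}_{s-2}\le C|g|_r^2\nrm{Z}_s.\label{eq:S2}
\end{gather}
All but finitely many elements of the sets $\mathcal F_j$ satisfy $|g|_r\le c$. After enlarging $C$, these inequalities hold for all of them.

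Consider the finite measures
\[
\mu_J=\sum_{j=j_0}^J\delta_j^{-1/2}\sum_{g\in\mathcal F_j}(\text{Dirac mass at }g)
\]
on $G$. Part (1) of the Ladder Lemma gives
\begin{equation}\label{eq:moment}
\sup_J\int|g|_r\,d\mu_J(g)<\infty\quad\text{for every }r.
\end{equation}
Part (2) gives a gain of $\sigma=1/16$ derivatives, as follows.

\begin{lemma}\label{lem:coercive}
For every integer $s$, with constants independent of $J$,
\[
\nrm{Z}_{s+\sigma}^2\le C\int\nrm{g_*Z-Z}_s^2\,d\mu_J(g)+C\nrm{Z}_s^2+2^{-J}\nrm{Z}_{s+1}^2 .
\]
\end{lemma}
\begin{proof}
Fix $j$, and write $\delta=\delta_j$, $\rho=\delta^{-4/5}$ and $R=(1+\rho^{-2}\Lambda^2)^{-1}$. The operator $R$ has norm at most $1$ on $H^s$, and at most $\rho^2$ from $H^{s-2}$ to $H^s$. From
\[
[R,\Lie_Y]=-\rho^{-2}R\,[\Lambda^2,\Lie_Y]\,R
\]
we see that $[R,\Lie_Y]$ has norm at most $C|Y|_r$ on $H^s$, uniformly in $\rho$. Also, $\Lie_Y-\nabla_Y$ has order zero. Therefore
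\[
\nrm{\Lambda^sR\Lie_YZ-\nabla_Y\Lambda^sRZ}_0\le C|Y|_r\nrm{Z}_s .
\]
Applying $R$ to the expression in \eqref{eq:S2}, we obtain for $g\in\mathcal F_j$:
\[
\nrm{\nabla_{\ell(g)}\Lambda^sRZ}_0\le\nrm{g_*Z-Z}_s+C\big(\rho^2|g|_r^2+|g|_r\big)\nrm{Z}_s\le\nrm{g_*Z-Z}_s+\delta^{2/5-o(1)}\nrm{Z}_s .
\]
By the Ladder Lemma, $\sum_{g\in\mathcal F_j}|\nabla_{\ell(g)}W|^2\ge c\delta^2|\nabla W|^2$ pointwise, for every field $W$. Squaring, summing over $g$ and multiplying by $\delta^{-1/2}$, we get
\begin{equation}\label{eq:level}
c\,\delta^{3/2}\nrm{RZ}_{s+1}^2\le\delta^{-1/2}\sum_{g\in\mathcal F_j}\nrm{g_*Z-Z}_s^2+\delta^{3/10-o(1)}\nrm{Z}_s^2 .
\end{equation}
For an eigenvalue $\lambda\in[\rho/2,\rho]$ of $\Lambda$,
\[
\delta^{3/2}\lambda^2(1+\lambda^2/\rho^2)^{-2}\ge\rho^{1/8}/16\ge\lambda^{2\sigma}/16 .
\]
As $j$ runs from $j_0$ to $J$, these intervals cover all eigenvalues up to $2^{4J/5}$, except for a fixed bounded range. Larger eigenvalues satisfy $\lambda^{2\sigma}\le2^{-J}\lambda^2$. The lemma follows by summing \eqref{eq:level} over $j$.
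\end{proof}

Let $Q_J=\int(1-g_*)\,d\mu_J(g)$, which is a bounded operator on each $H^s$. For $0<t\le1$, let $P_{J,t}=e^{-tQ_J}$. Expanding the exponential, we have
\[
P_{J,t}Z=\int h_*Z\,dp_{J,t}(h),\qquad p_{J,t}=e^{-t\mu_J(G)}\sum_{k\ge0}\frac{t^k}{k!}\,\mu_J^{*k},
\]
and $p_{J,t}$ is a probability measure carried by a countable subset of $G$.

\begin{lemma}[The Smoothing Lemma]\label{lem:smoothing}
For integers $s$ and $r,q,\nu\ge1$, and smooth $Z$, the following hold.
\begin{enumerate}[\bfseries(1)]
\item $\int N_r(h)^q\,dp_{J,t}\le C$ and $\int\nrm{h_*Z}_s^2\,dp_{J,t}\le C\nrm{Z}_s^2$, uniformly in $J$ and $t$.
\item $\nrm{P_{J,t}Z-Z}_{s-1}\le Ct\nrm{Z}_s$, uniformly in $J$ and $t$.
\item If $s\ge0$, then $\limsup_{J\to\infty}\nrm{P_{J,t}Z}_s\le C(s,\nu,t)\nrm{Z}_{-\nu}$.
\end{enumerate}
\end{lemma}
\begin{proof}
A submultiplicative function $\varphi>0$ on $G$ with $\varphi(\id)=1$ satisfies
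\[
\int\varphi\,dp_{J,t}\le\exp\Big(t\int(\varphi-1)\,d\mu_J\Big).
\]
Take for $\varphi$ either $N_r^q$ or the squared norm of $h_*$ on $H^s$. Then (E2), \eqref{eq:S1} and \eqref{eq:moment} give (1). In particular, the $P_{J,t}$ are uniformly bounded on each $H^s$. By \eqref{eq:S1} and \eqref{eq:moment}, the $Q_J$ are uniformly bounded from $H^s$ to $H^{s-1}$. This gives (2).

For (3) we use Nash's differential inequality \cite{Nash}. Normalize $\nrm{Z}_{-\nu}=1$, and let $Z_t=P_{J,t}Z$ and $y(t)=\nrm{Z_t}_s^2$. For $J$ large, depending on $Z$, we have $2^{-J}\nrm{Z_t}_{s+1}^2\le1$ for all $t\le1$. By \eqref{eq:S1}, \eqref{eq:moment} and Lemma \ref{lem:coercive},
\[
y'=-\int\Big(\nrm{Z_t-g_*Z_t}_s^2+\nrm{Z_t}_s^2-\nrm{g_*Z_t}_s^2\Big)d\mu_J\le-c\nrm{Z_t}_{s+\sigma}^2+Cy+C .
\]
Since $\nrm{Z_t}_{-\nu}\le C$, interpolation gives $\nrm{Z_t}_{s+\sigma}^2\ge c\,y^{1+\kappa}$, with $\kappa=\sigma/(s+\nu)$. So $y'\le-cy^{1+\kappa}+Cy+C$. For $t>0$, this bounds $y(t)$ independently of $y(0)$.
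\end{proof}

We record a consequence for use on the sphere.

\begin{cor}\label{cor:weak}
A smooth vector field $X$ in the $H^{-\nu}$-closure of $\g$ belongs to $\g$.
\end{cor}
\begin{proof}
Fix $s\ge0$ and $\eta>0$. Choose $t$ so that $\nrm{P_{J,t}X-X}_s<\eta$ for all $J$. Then choose $X'\in\g$ with $C(s,\nu,t)\nrm{X-X'}_{-\nu}<\eta$. For large $J$, we have $\nrm{P_{J,t}X'-X}_s<2\eta$. Since $\g$ is a closed $G$-invariant subspace, it contains $P_{J,t}X'$, and hence $X$.
\end{proof}

\section{Conclusions}\label{sec:concl}

\subsection{Proof of Theorem A}

The values of $\g$ at $x_0$ form an $H$-invariant subspace, so it suffices to prove that $\g\ne0$. By Lemma \ref{lem:elliptic}, we may assume that a characteristic covector exists. The results of the last two sections are then available.

The unit characteristic covectors form a compact set. By the Contraction Lemma, there are a neighbourhood $\mathcal U$ of this set and a finite set $F\subset G$ such that every $\xi\in\mathcal U$ satisfies $|(h^{-1})^*\xi|\le1/2$ for some $h\in F$. Let $B\ge1$ bound the norms on $L^2$ of the operators $h_*$, $h\in F$.

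\begin{claim}\label{cl:garding}
There are an integer $\nu\ge1$ and $\varepsilon>0$ with the following property. If
\[
\nrm{Z}_{-\nu-1}\le\varepsilon\nrm{Z}_{-\nu}\quad\text{and}\quad\nrm{\D Z}_0\le\varepsilon\nrm{Z}_{-\nu},
\]
then $\nrm{h_*Z}_{-\nu}\ge2B\nrm{Z}_{-\nu}$ for some $h\in F$.
\end{claim}
\begin{proof}
For $T>0$, the quadratic form
\[
q(Z)=\sum_{h\in F}\nrm{h_*Z}_{-\nu}^2+T\nrm{\D Z}_{-\nu-1}^2
\]
is given by a pseudodifferential operator of order $-2\nu$. Its principal symbol, at a unit covector $\xi$ and a vector $v$, is
\[
\sum_{h\in F}|(h^{-1})^*\xi|^{-2\nu}\,|\det Dh|\,|Dh\,v|^2+T\,|v\otimes\xi\bmod\h|^2 .
\]
On $\mathcal U$, the first term is at least $b4^\nu|v|^2$, with $b>0$ independent of $\nu$. Choose $\nu$ so that $b4^\nu/2\ge4B^2\#F+2$. Outside of $\mathcal U$, the second term is at least $b4^\nu|v|^2$ if $T$ is large. G\aa rding's inequality \cite{Tay} gives
\[
q(Z)\ge(4B^2\#F+2)\nrm{Z}_{-\nu}^2-C\nrm{Z}_{-\nu-1}^2 .
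\]
The claim follows for small $\varepsilon$.
\end{proof}

Choose $g_j\in\mathcal F_j$ with $|g_j|_0\ge c\delta_j$, and let $Y_j=\ell(g_j)/\delta_j$. All norms of $Y_j$ are at most $\delta_j^{-o(1)}$. Since
\[
c\le|Y_j|_0\le C\nrm{Y_j}_n\le C\nrm{Y_j}_{-\nu}^{1/2}\nrm{Y_j}_{2n+\nu}^{1/2},
\]
we also have $\nrm{Y_j}_{-\nu}\ge\delta_j^{o(1)}$.

\begin{claim}\label{cl:low}
For large $j$ there are $h_j\in G$, with $N_r(h_j)\le\delta_j^{-o(1)}$ for every $r$, such that $\alpha_j=\nrm{(h_j)_*Y_j}_{-\nu}$ equals $\delta_j^{o(1)}$ and $Z_j=(h_j)_*Y_j/\alpha_j$ satisfies $\nrm{Z_j}_{-\nu-1}>\varepsilon$.
\end{claim}
\begin{proof}
Let $k_j=1+\log_2(\nrm{Y_j}_0/\nrm{Y_j}_{-\nu})$, so that $k_j=o(j)$. Uniformly over the products $h$ of at most $k_j$ elements of $F$, we have $N_r(h)\le\delta_j^{-o(1)}$. Applying (E4) and \eqref{eq:D} to $hg_jh^{-1}\in G$, we also get $\nrm{\D h_*Y_j}_0\le\delta_j^{1-o(1)}$.

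Starting from $Z=Y_j$, replace $Z$ by the field $h_*Z$ given by Claim \ref{cl:garding}, for as long as $\nrm{Z}_{-\nu-1}\le\varepsilon\nrm{Z}_{-\nu}$. The norm $\nrm{Z}_{-\nu}$ never decreases, so the hypothesis on $\D Z$ holds during the first $k_j$ steps. Each step at least doubles the ratio $\nrm{Z}_{-\nu}/\nrm{Z}_0$, which cannot exceed $1$. So the process stops in fewer than $k_j$ steps. Let $h_j$ be the product of the elements used.
\end{proof}

By part (2) of the Smoothing Lemma, we may fix $t>0$ such that $\nrm{P_{J,t}Z_j}_{-\nu-1}\ge\varepsilon/2$ for all $J$ and $j$. By part (3), we may choose $J=J(j)$ so large that $X_j=P_{J,t}Z_j$ satisfies
\[
\nrm{X_j}_s\le C(s,\nu,t)+1\quad\text{for }0\le s\le j .
\]
Along a subsequence, $X_j$ converges in $C^\infty$ to a field $X\ne0$. It remains to realize the averages $X_j$ by products in $G$.

\begin{claim}
$X\in\g$.
\end{claim}
\begin{proof}
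Fix $r$, and let $m=\lfloor\delta_j^{-1/2}\rfloor$. Draw $f_1,\dots,f_m$ independently with law $p_{J(j),t}$. By part (1) of the Smoothing Lemma,
\[
\mathbb E\,\Big\|\frac1m\sum_i(f_i)_*Z_j-X_j\Big\|_{r+n}^2\le\frac Cm\nrm{Z_j}_{r+n}^2\le\delta_j^{1/2-o(1)},\qquad
\mathbb E\sum_iN_{r+3}(f_i)^4\le Cm .
\]
Fix an outcome for which both random variables are at most three times these bounds. Let
\[
\phi_i=(f_ih_j)\,g_j\,(f_ih_j)^{-1},\qquad\gamma_j=\phi_1\cdots\phi_m\in G .
\]
We have $N_{r+3}(f_ih_j)^2|g_j|_{r+1}\le\delta_j^{3/4-o(1)}$, so (E4) applies. It gives
\[
\sum_i\big|\ell(\phi_i)-\delta_j\alpha_j(f_i)_*Z_j\big|_{r+1}\le m\,\delta_j^{2-o(1)},\qquad\sum_i|\phi_i|_{r+1}\le m\,\delta_j^{1-o(1)} .
\]
By (E3),
\[
\Big|\ell(\gamma_j)-\delta_j\alpha_j\sum_i(f_i)_*Z_j\Big|_r\le\delta_j^{1-o(1)} .
\]
Divide by $t_j=m\delta_j\alpha_j=\delta_j^{1/2+o(1)}$. Since $H^{r+n}\subset C^r$, we obtain $\ell(\gamma_j)/t_j\to X$ in $C^r$ along the subsequence. As $r$ is arbitrary, Lemma \ref{lem:euler} applies.
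\end{proof}

This completes the proof of Theorem A. \qed

\section{Characterization of the transitive groups of the sphere}\label{sec:sphere}

Let $G\subset\Diff_+(\US)$ be closed and transitive. The sphere has no line field, so by Theorem A the algebra $\g$ spans every tangent space. The group $G^0$ generated by its flows is therefore transitive. Products of two flows give smooth local sections of its orbit maps, so any $G^0$-invariant field of geometric objects is smooth.

Let $\g_x^k$ consist of the fields in $\g$ vanishing to order at least $k$ at $x$, and let $\g_x=\g_x^1$. Let $\mathcal P_d$ be the space of homogeneous polynomial vector fields of degree $d$ on $T_x\US$, and let $L_d\subset\mathcal P_d$ consist of the degree $d$ Taylor terms of the elements of $\g_x^d$. Then $L_0=T_x\US$ and $[L_d,L_e]\subset L_{d+e-1}$. In particular, $\partial_vL_{d+1}\subset L_d$ for every vector $v$.

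For $d\ge1$, we have $\mathcal P_d=\mathcal S_d\oplus\mathcal E_d$. Here $\mathcal S_d$ consists of the divergence free fields, and $\mathcal E_d$ of the polynomial multiples of the Euler field $E$. These are irreducible modules over $\mathcal S_1=\mathfrak{sl}_2$, of dimensions $d+2$ and $d$. We put $\mathcal S_0=\mathcal P_0$. For $v\ne0$, the operator $\partial_v$ maps $\mathcal P_{d+1}$ onto $\mathcal P_d$, and $\mathcal S_{d+1}$ onto $\mathcal S_d$.

The finite dimensional case is classical, and is dealt with at the end. Until then, we assume that $\dim\g=\infty$. We begin with the relevant part of Lie's local classification.

\begin{lemma}\label{lem:types}
One of the following holds:
\begin{itemize}
\item[(W)] $L_d=\mathcal P_d$ for every $d$;
\item[(S)] $L_1\supset\mathcal S_1$, and $L_d=\mathcal S_d$ for every $d\ge2$.
\end{itemize}
\end{lemma}
\begin{proof}
No $L_d$ vanishes. Otherwise, the $d$-jet of $X\in\g$ would be a smooth linear function of its $(d-1)$-jet. The latter would then solve a linear differential equation along every path, and $\g$ would be finite dimensional.

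Suppose that $L_1$ does not contain $\mathfrak{sl}_2$, so that it is solvable. It does not consist of scalars, for that would force $L_2=0$. So it preserves exactly one or two complex lines. If they are real, we obtain a line field on the simply connected sphere, which is impossible. If they are conjugate, $\g$ preserves a smooth conformal structure, and $\dim\g\le6$. Thus $L_1\supset\mathfrak{sl}_2$, and each $L_d$ is an $\mathfrak{sl}_2$-submodule.

For $d\ge1$, the space $L_{d+1}$ contains $\mathcal S_{d+1}$ or $\mathcal E_{d+1}$. As $\partial_v(pE)=(\partial_vp)E+pv$ does not lie in $\mathcal E_d$ when $p,v\ne0$, in both cases $L_d\supset\mathcal S_d$. Finally, suppose that $L_d=\mathcal P_d$ for some $d\ge2$. The same holds in lower degrees, by differentiation. It also holds in degree $d+1$, because $[\mathcal S_2,\mathcal E_d]$ contains fields of nonzero divergence. Induction gives (W).
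\end{proof}

Let $\Sigma\subset\Diff(\US)$ be the group of diffeomorphisms preserving every field of $\g$.

\begin{lemma}\label{lem:two}
Either $\Sigma=\{\id\}$, or $\Sigma=\{\id,\tau\}$ for a free involution $\tau$ commuting with $G$. If $y\notin\Sigma x$, then the values of $\g_x^k$ at $y$ fill $T_y\US$, for every $k$.
\end{lemma}
\begin{proof}
Since $G^0$ is transitive, $\Sigma$ acts freely. Orientation preserving diffeomorphisms of the sphere have fixed points, so $\#\Sigma\le2$. As $G$ normalizes $\Sigma$, it commutes with it.

The spaces of values of $\g_x^k$ at $y$ decrease with $k$, and stabilize at some $W\subset T_y\US$. Since $[\g_y,\g_x^{k+1}]\subset\g_x^k$, the space $W$ is invariant under $\mathfrak{sl}_2$. We assume that $W=0$, so that $\g_x^k\subset\g_y$ for some $k$, and prove that $y\in\Sigma x$.

Let $L'_d\subset L_d$ be the spaces of leading terms at $x$ of the elements of $\g_y$. They equal $L_d$ for $d\ge k$, and $\sum_d\dim(L_d/L'_d)$ is the codimension of $\g_y$, which is $2$. Suppose that $L'_0$ contains a vector $v\ne0$. Then $\partial_vL'_{d+1}\subset L'_d$. By downward induction, $L'_d=\mathcal P_d$ for all $d$ in case (W), and $L'_d\supset\mathcal S_d$ for all $d$ in case (S). The codimension would be at most $1$. So $L'_0=0$, which means that $\g_y=\g_x$.

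By the orbit theorem \cite{Sus}, the $G^0$-orbit of $(x,y)$ is then an immersed surface in $\US\times\US$, on which both projections are local diffeomorphisms. Being equivariant, they are coverings, and hence diffeomorphisms. The orbit is thus the graph of an element of $\Sigma$ taking $x$ to $y$.
\end{proof}

We must now pass from information on jets to global information on $\g$. In case (W), we use a central polynomial in the sense of \cite{Raz}. We construct the one we need. Write $s_k(a_1,\dots,a_k)=\sum_\pi\operatorname{sgn}(\pi)\,a_{\pi(1)}\cdots a_{\pi(k)}$. For elements $Y_1,\dots,Y_8,Z_1,\dots,Z_8$ of a Lie algebra, put
\begin{gather*}
d_i(Y)=(-1)^{i-1}s_7(\ad Y_1,\dots,\widehat{\ad Y_i},\dots,\ad Y_8),\\
S(Y;Z)=\sum_{i,j}d_j(Y)\,d_i(Z)\,\ad Y_j\,\ad Z_i .
\end{gather*}
The operator $S$ is multilinear, alternating in the $Y_j$, and alternating in the $Z_i$.

\begin{lemma}\label{lem:central}
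If $Y$ and $Z$ are bases of $\mathfrak{sl}_3(\RR)$, then $S(Y;Z)$ acts on $\mathfrak{sl}_3(\RR)$ as a nonzero scalar.
\end{lemma}
\begin{proof}
A change of basis multiplies $S$ by a determinant. After complexifying, we may thus take both bases equal to an orthonormal basis $e_1,\dots,e_8$ of $\mathfrak{su}(3)$. The matrices $f_i=\ad e_i$ are real and antisymmetric. The $d_i$ are real and symmetric, since $7+\binom72$ is even.

We first check that the $d_i$ do not all vanish. Let $x=\sum\vartheta_ie_i$ and $\Delta=\sum\vartheta_i\ad e_i$, where the $\vartheta_i$ are anticommuting variables. The coefficients of $\Delta^7$ are the $\pm d_i$. Since $\Delta^2=\ad(x^2)$, for a $3\times3$ matrix $b$ we have
\[
\Delta^7b=\sum_{k=0}^3(-1)^k\binom3k\big(x^{7-2k}bx^{2k}-x^{6-2k}bx^{2k+1}\big).
\]
The map $b\mapsto ubw$ has trace $\tr u\,\tr w$. The traces of $x$ and of its positive even powers vanish. So the map $b\mapsto x\,\Delta^7b$ has trace $6\tr x^5\,\tr x^3$. This is nonzero, because $\tr x^3$ and $\tr x^5$ are the standard generators of the cohomology ring of $\mathrm{SU}(3)$. As $\Delta$ kills the scalar matrices, some $d_i$ is nonzero.

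Let $c_{jik}$ be the structure constants, which are totally antisymmetric. By equivariance, $[f_j,d_i]=\sum_kc_{jik}d_k$. By Schur's lemma, $\sum d_if_i$ and $S$ are scalars. The first one has trace zero, so it vanishes. Hence $T_j=\sum_id_if_jf_i$ equals $\sum_{i,k}c_{jik}d_if_k$, and
\[
T_j+T_j^{\mathsf T}=\sum_{i,k}c_{jik}[d_i,f_k]=\sum_{i,k,l}c_{jik}c_{lik}d_l=\kappa d_j,\qquad\kappa>0 .
\]
Therefore $\tr S=\sum_j\tr(d_jT_j)=\frac\kappa2\sum_j\tr d_j^2>0$.
\end{proof}

\begin{lemma}\label{lem:W}
In case (W), $\g$ consists of all the $\Sigma$-invariant vector fields.
\end{lemma}
\begin{proof}
Let $Y_j$, $Z_i$ and $X$ be vector fields on a surface. In a chart, each monomial of $S(Y;Z)X$ carries exactly $16$ derivatives. By alternation, the $Y_j$ enter through determinants in eight distinct jet coordinates. There are two such coordinates of order zero and four of order one. So the $Y_j$ use at least $8$ derivatives, and equality requires that no order exceeds two. The same is true of the $Z_i$.

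It follows that $X$ is not differentiated. Thus $S(Y;Z)X=AX$, for a smooth field of endomorphisms $A$ which depends only on the $2$-jets of the $Y_j$ and $Z_i$. Suppose that, in a chart centred at $x$, both families have the $2$-jets of a basis of the projective algebra
\[
\langle\partial_a,\;x_a\partial_b,\;x_aE\rangle\cong\mathfrak{sl}_3(\RR).
\]
Applying Lemma \ref{lem:central} to constant fields $X$, we see that $A(x)$ is a nonzero scalar.

Let $\mathcal A$ be the closed, $G$-invariant algebra of smooth fields of endomorphisms $A$ with $A\g\subset\g$. Let $y\notin\Sigma x$. By Lemma \ref{lem:two}, there is $Y_1\in\g_y^3$ with $Y_1(x)\ne0$. Choose a chart at $x$ in which $Y_1=\partial_1$. In case (W), the other fifteen fields can be chosen in $\g$ with the $2$-jets required above. We obtain $A\in\mathcal A$ such that $A(x)$ is a nonzero scalar and $A(y)=0$.

The values of $\mathcal A$ at a point contain the identity and are invariant under $\mathrm{SL}_2$. So either all elements of $\mathcal A$ are scalar, or their values fill $\End(T_x\US)$. In the second case, choose $A_1,A_2\in\mathcal A$ with $[A_1,A_2]^2(x)\ne0$, and replace $A$ by $[AA_1,AA_2]^2$. This is scalar, being the square of a traceless $2\times2$ matrix.

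Thus the scalar elements of $\mathcal A$ form a closed unital subalgebra of $C^\infty(\US/\Sigma)$ which separates points. Their differentials span a nonzero invariant subbundle of the cotangent bundle, and hence all of it. By Nachbin's theorem \cite{Nac}, these properties force the subalgebra to be $C^\infty(\US/\Sigma)$. So $\g$ is a module over this ring, and it spans every tangent space. A partition of unity finishes the proof.
\end{proof}

\begin{lemma}\label{lem:S}
In case (S), $G$ preserves an area form $\omega$, and $\g$ consists of all the $\Sigma$-invariant vector fields preserving $\omega$.
\end{lemma}
\begin{proof}
The connections on $\Lambda^2T^*\US$ at $x$ form an affine space over $T_x^*\US$, on which $\g_x$ acts. A field $X\in\g_x^2$ acts as the translation by $\pm d(\operatorname{div}X)(x)$, which vanishes in case (S). So the action factors through $L_1$. The ideal $\mathfrak{sl}_2$ has a fixed point, by Whitehead's lemma. It is unique, and so it is fixed by $L_1$.

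This defines a smooth $G$-invariant connection. Its curvature is an exact invariant $2$-form, so it vanishes. Hence there is a parallel area form $\omega$, unique up to a constant. The group $G$ preserves it, since it preserves the total area. If $\Sigma=\{\id,\tau\}$, then $\tau^*\omega$ is a constant multiple of $\omega$, and so $\tau^*\omega=-\omega$.

Let $\mathcal H$ be the space of Hamiltonians of mean zero of the fields in $\g$. Let $\mathcal O$ be the space of all smooth functions of mean zero which, if $\tau$ exists, satisfy $u\circ\tau=-u$. We have $\mathcal H\subset\mathcal O$, and we must prove equality.

Let $\Pi$ be the orthogonal projection of $L^2(\omega)$ onto the closure of $\mathcal H$. It commutes with $G$, and thus with the fields of $\g$. In particular, it maps smooth functions to smooth functions. Its Schwartz kernel is annihilated by the fields $(X,X)$ on $\US\times\US$, for $X\in\g$. By Lemma \ref{lem:two}, these fields span the tangent spaces outside of the graphs of the elements of $\Sigma$. The complement of the graphs is connected, so the kernel equals a constant $\kappa$ there.

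Consequently, the operator $u\mapsto\Pi u-\kappa\int u\,\omega$ does not enlarge supports. Here it acts on all functions if $\Sigma$ is trivial, and otherwise on odd functions, seen as sections of a line bundle over $\US/\Sigma$. By Peetre's theorem \cite{Pee}, it is a differential operator. It is bounded on $L^2$, so it has order zero. It commutes with $G$, so it is a constant. Thus $\Pi$ is a scalar on $\mathcal O$, and this scalar is $1$ because $\mathcal H\ne0$.

It follows that the Hamiltonian field of any $u\in\mathcal O$ lies in the $H^{-1}$-closure of $\g$. Since $\h_x\supset\mathfrak{sl}_2$, characteristic covectors exist, and Corollary \ref{cor:weak} gives $u\in\mathcal H$.
\end{proof}

\subsection{Proof of Theorem B}

Suppose first that $\dim\g=\infty$. If $\tau$ exists, then $\US/\Sigma$ is a projective plane, and after a conjugacy $\tau$ is the antipodal map. In case (S), Moser's theorem \cite{Moser}, applied to the density $|\omega|$ on $\US/\Sigma$, allows us to assume also that $\omega$ is a multiple of the standard area form.

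By Lemmas \ref{lem:two}, \ref{lem:W} and \ref{lem:S}, $G$ is then contained in one of the groups $\Diff_+(\US)$, $\Ant$, $\Diff_\lambda$ or $\Ant_\lambda$, and has the same Lie algebra. Note that $\Ant\cong\Diff(\RR\mathrm P^2)$. Each of the four groups is connected by smooth isotopies \cite{Sma,EE,Moser}. The endpoint of such an isotopy is a $C^\infty$ limit of products of flows of its time-dependent generator, frozen on short intervals. So $G$ is the whole group.

Suppose now that $\dim\g<\infty$. Then $G^0$ is a connected Lie group acting smoothly, effectively and transitively on the sphere. By Mostow's classification \cite{Mos}, after a conjugacy it is $\Rot$, $\Mob$ or $\Lin$. In each case $\Rot$ is a maximal compact subgroup.

Any $g\in G$ normalizes $G^0$. Maximal compact subgroups are conjugate, and all automorphisms of $\mathrm{SO}(3)$ are inner. So, after multiplying $g$ by an element of $G^0$, we may assume that it commutes with $\Rot$. Then $g=\pm\id$, and $g=\id$ because it preserves orientation. Thus $G=G^0$.

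Lastly, no two of the seven groups are conjugate. The first three have dimensions $3$, $6$ and $8$. The other four are infinite dimensional, and are distinguished by whether they preserve an area form and whether they commute with a free involution. \qed

\subsection{Proof of Theorem C}

In each case the closure of $\Gamma$ is transitive, so Theorem B applies to it. The groups $\Rot$, $\Lin$, $\Ant_\lambda$ and $\Ant$ send antipodal pairs to antipodal pairs, so they are not $2$-transitive. This gives (1). The M\"obius group is not $4$-transitive, while $\Diff_\lambda$ and $\Diff_+(\US)$ are arc $k$-transitive for every $k$. This gives (2). Finally, $\Mob$ is $2$-transitive, preserves no area form, and is not properly contained in a conjugate of itself. So (3) follows from (1). \qed

\end{document}
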